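# Two reflections determine the Lawson surfaces ξ_{g,1}

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M\subset\mathbb S^3$ be a closed embedded minimal surface of genus $g\ge2$. Suppose two orthogonal mirrors of $M$ cut it into four discs. We prove that $M$ is the Lawson surface $\xi_{g,1}$. In genus two a single mirror suffices, provided it meets $M$ in more than one curve. Consequently the hemisphere contains exactly one embedded free boundary minimal pair of pants, up to congruence. This last statement assumes no symmetry.

## 1. Introduction

Seo [Se] proved that an embedded free boundary minimal annulus in $\mathbb B^3$ with two planes of symmetry is the critical catenoid. The underlying question is whether topology determines an embedded minimal surface.

For discs and annuli the answer is now known. Discs in $\mathbb B^3$ are flat (Nitsche [Ni]). Parise–Zhu [PZ] and Chodosh–Gianocca [CG] removed the symmetry assumption for annuli, and [PZ] also treats spherical caps. In $\mathbb S^3$ the corresponding results are Almgren's theorem for spheres [Al] and Brendle's for tori [Br].

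For compact surfaces of negative Euler characteristic in these spaces, the uniqueness theorems I know of assume a large symmetry group. Kapouleas–Wiygul [KW2] characterized Lawson's surfaces [La] by their genus and their symmetries. Kusner–Lü–Wang [KLW] obtained characterizations using certain subgroups, whose order still grows with the genus. Espinar–Pérez [EP] characterized $\xi_{2,1}$ using a group of order 16.

We need only a group of order four in every genus, and a group of order two in genus two. Let $\rho_j$ be the reflection $x_j\mapsto-x_j$ of $\mathbb S^3\subset\mathbb R^4$, and put
$$G=\langle\rho_3,\rho_4\rangle,\qquad C=\{x_3=x_4=0\}.$$

**Theorem A.** *Let $M\subset\mathbb S^3$ be a closed embedded $G$-invariant minimal surface of genus $g\ge2$. Suppose that $M\cap\{x_3,x_4\ge0\}$ is a disc, or equivalently that $M$ meets $C$ in $2g+2$ points. Then $M$ is the Lawson surface $\xi_{g,1}$. It is unique up to a rotation of the $(x_1,x_2)$-plane.*

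**Theorem B.** *Let $M\subset\mathbb S^3$ be a closed embedded minimal surface of genus $g\ge2$ whose conformal structure is hyperelliptic. If $M$ is invariant under a reflection whose mirror meets it in $g+1$ circles, then $M$ is congruent to $\xi_{g,1}$.*

**Corollary C.**

1. *Up to congruence, half of $\xi_{2,1}$ is the only properly embedded free boundary minimal surface in the hemisphere $\mathbb S^3_+$ with genus zero and three boundary components.*
2. *A closed embedded minimal surface of genus two in $\mathbb S^3$ is congruent to $\xi_{2,1}$ if it has a mirror meeting it in a disconnected set, or if it has two orthogonal mirrors.*

We do not settle the pair of pants in the Euclidean ball, nor genus two in $\mathbb S^3$ without symmetry.

**Method.** We first prove that *every* surface in Theorem A has $G$-invariant Morse index exactly $2g+1$ and is nondegenerate modulo rotation. All such surfaces therefore count with the same sign in a mapping degree. We then compute the degree by shortening the circle $C$ through metrics of positive Ricci curvature. When $C$ is short, every solution is close to Scherk's singly periodic surface, and there is at most one.

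Several ingredients come from earlier work. Proposition 2(a),(b) follows the radial graph arguments of [FS, KM]. Proposition 2(c) is a spherical version of the theorem of [CG]. The upper index bound uses the comparison of area and energy in [EM, FS]. Stream functions were used on annuli in [PZ], and the degree is modelled on White's [W1]. The index of $\xi_{g,1}$ itself was computed in [KW1].

## 2. Notation and quoted results

Write
$$z=x_1+ix_2=\sin t\,e^{i\varphi},\qquad w=x_3+ix_4=\cos t\,e^{i\theta},\qquad 0\le t\le\pi/2 .$$
Thus $C=\{t=\pi/2\}$. Let $C'=\{t=0\}$. We write $N$ for the unit normal of a surface and $A$ for its second fundamental form.

Consider a $G$-invariant metric and a closed connected embedded minimal surface $M$ of positive genus. If $M$ is $\rho_j$-invariant, it meets the mirror orthogonally. Otherwise it would locally be an invariant graph over the mirror, and so would equal the mirror. It follows that $N$ is equivariant.

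If $M$ is $G$-invariant, its *quarter* $H=M\cap\{x_3,x_4\ge0\}\cong M/G$ is connected. It has a right-angled corner at each point of $M\cap C$, and
$$2-2g=4\chi(H)-\#(M\cap C).\tag{1}$$
This proves the equivalence in Theorem A. Put $k=g+1\ge3$. When $H$ is a disc, its $2k$ sides alternate between *lower* sides, where $\theta=0$, and *upper* sides, where $\theta=\pi/2$. Lawson's $\xi_{g,1}$ has this form [La, KW1].

We use the following results.

- **(R)** [Ro] A great sphere cuts any other closed embedded minimal surface in the round $\mathbb S^3$ into exactly two connected pieces.
- **(E)** If a metric on $\mathbb S^3$ has $\mathrm{Ric}\ge\kappa>0$, then a closed embedded minimal surface is connected (Frankel) and has $\lambda_1\ge\kappa/2$ [CW]. Hence its area is at most $16\pi(g+1)/\kappa$ [YY].
- **(W)** [W2] Take smoothly converging metrics on a 3-manifold, and properly embedded minimal surfaces with locally bounded area and genus. A subsequence converges to a smooth properly embedded minimal surface. The convergence is smooth, with multiplicity, away from a discrete set. It is smooth everywhere on components of multiplicity one.
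- **(MW)** [MW] A connected properly embedded minimal surface in $\mathbb R^3$ with infinite symmetry group and $\lim R^{-2}\mathrm{Area}(M\cap B_R)<3\pi$ is a plane, a catenoid or a singly periodic Scherk surface.
- **(MR)** [MR2] Let $\nu$ be a nonconstant holomorphic map from a closed Riemann surface to $\mathbb S^2$, with all branch values on one great circle. Then the kernel of $\Delta+|\nabla\nu|^2$ is spanned by the components of $\nu$.

Under (E), a closed limit in (W) has multiplicity one. Otherwise, logarithmic cutoff functions on two different sheets would force $\lambda_1\to0$. This is the compactness theorem of Choi–Schoen [CS].

## 3. Surfaces with a planar half

In Sections 3 and 4 the metric is round.

**Lemma 1** (cf. [Ch]). *Let $u\not\equiv0$ solve a smooth linear second order elliptic equation on a surface of genus zero. Suppose $\{u>0\}$ and $\{u<0\}$ are connected. Then $u$ and $\nabla u$ have no common interior zero. At a boundary point across which $u$ extends as an even solution, $u$ vanishes to order at most two.*

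*Proof.* Otherwise four consecutive nodal sectors of alternating sign meet at the point. Join the two positive sectors inside $\{u>0\}$. This gives a Jordan curve separating the two negative sectors, a contradiction. ∎

By Courant's theorem, it follows that a second closed or Neumann eigenvalue on such a surface has multiplicity at most three.

**Proposition 2.** *Let $M$ be a closed embedded $\rho_4$-invariant minimal surface of genus at least two. Suppose $\Sigma=M\cap\{x_4\ge0\}$ has genus zero, and put $y=(x_1,x_2,x_3)$. Then:*

*(a) $N_4\ne0$ in the interior of $\Sigma$, $A\neq0$ on $\partial\Sigma$, and $y\ne0$.*

*(b) The map $\Pi=y/|y|:\Sigma\to\mathbb S^2$ is injective.*

*(c) $\lambda_1(M)=2$, and the eigenspace is spanned by $x_1,\dots,x_4$.*

*(d) $\mathrm{Area}(M)\le8\pi$.*

*Proof.* (a) Suppose $N_4(p)=0$. The function $u=N(p)\cdot x$ is even, and by (R) it has two nodal domains on $\Sigma$. It vanishes at $p$ together with its gradient, and its Hessian there is $\pm A(p)$. By Lemma 1, $p\in\partial\Sigma$ and $A(p)\ne0$. This applies to every boundary point. If $y(p)=0$, then $p=e_4$ would be an interior point with $N_4(p)=0$.

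(b) The Jacobian of $\Pi$ is a nonvanishing multiple of $N_4$. Along $\partial\Sigma$ the function $N_4$ vanishes simply, by (a), and $\ker d\Pi=\mathbb Re_4$ is transverse to $\partial\Sigma$. So $\Pi|_M$ has a fold there, and a collar of each boundary circle in $\Sigma$ maps to one side of that circle. Attach to $\Sigma$ the Jordan disc on the other side. We obtain a local homeomorphism from a closed connected surface to $\mathbb S^2$, which must be a homeomorphism.

(c) Odd eigenfunctions are Dirichlet eigenfunctions of $\Sigma$, and $x_4>0$ is the first of these. For even eigenfunctions, by the multiplicity bound it suffices to show that $q(f)=\int_\Sigma|\nabla f|^2-2f^2$ has index at most one.

For $F\in C^\infty(\mathbb S^2)$ put
$$b(F)=q(|y|\,F\circ\Pi)=\int_\Sigma|y|^2\big(|\nabla(F\circ\Pi)|^2-|\nabla\Pi|^2(F\circ\Pi)^2\big).$$
The functions $F\circ\Pi$ are dense in $H^1(\Sigma)$. Indeed, they include all smooth functions that near $\partial\Sigma$ depend only on the point of $\partial\Sigma$ nearest to $\Pi$. Linear functions lie in the kernel of $b$.

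Suppose $b$ is negative definite on a two-dimensional space. Average $b(F\circ R)$ over $R\in SO(3)$ with a smooth weight concentrated near the identity. Then add a small multiple of $b_0(F)=\int_{\mathbb S^2}|\nabla F|^2-2F^2$. The resulting form $b_1$ is elliptic with smooth coefficients. It has index at least two, and its kernel contains the linear functions.

Let $\mu_0<\mu_1\le\cdots$ be the eigenvalues of $(1-\tau)b_0+\tau b_1$. Zero always has multiplicity at least three. Whenever $\mu_1=0$, the multiplicity bound gives $\mu_4>0$. So the set of $\tau\in[0,1]$ with $\mu_1=0$ is open as well as closed. It contains $0$, hence also $1$. This contradicts the index of $b_1$.

(d) Embed $\Sigma$ conformally in $\mathbb S^2$ with centre of mass zero (Hersch's lemma). Testing (c) with the three coordinates gives $2\,\mathrm{Area}(\Sigma)\le8\pi$. ∎

**Lemma 3.** *No nonzero quadratic form on $\mathbb R^4$ vanishes on a closed minimal surface $M\subset \mathbb S^3$ of genus at least two.*

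*Proof.* The Hopf differential vanishes at some point $p$. Differentiating twice at $p$ shows that the form vanishes on the hyperplane $\mathbb Rp\oplus T_pM$. It is therefore a product of two linear forms. By analyticity $M$ would be a great sphere. ∎

**Theorem A implies Theorem B and Corollary C.** Let the reflection in Theorem B be $\rho_4$. Since it fixes $g+1$ circles, $\Sigma$ has genus zero. Write $M$ as the curve $\eta^2=P(\xi)$, with $P$ real and $\rho_4$ acting by conjugation. Having $g+1\ge3$ real ovals forces all $2g+2$ branch points to be real. So $\sigma(\xi,\eta)=(\bar\xi,-\bar\eta)$ is an anticonformal involution that commutes with $\rho_4$ and preserves $\Sigma$. The two involutions have exactly $2g+2$ common fixed points.

Following [MR1], choose a Möbius map $F$ of $\mathbb S^3$ such that $F\circ x\circ\sigma$ has mean zero. Proposition 2(c) and conformal invariance of the Willmore energy give
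$$2|M|\le\int_M|\nabla(F\circ x\circ\sigma)|^2=2|F(M)|\le2|M|.$$
Equality on the right makes $F(M)$ minimal. Since $M$ is not totally geodesic, $F$ is then an isometry. Equality on the left gives $x\circ\sigma=Lx$ with $L$ linear, and Lemma 3 shows that $L$ is orthogonal.

The involution $L$ fixes $e_4$. By Proposition 2(b) it reverses the orientation of $\mathbb S^2$, and it has fixed points there. So it is a reflection, which we may take to be $\rho_3$. Theorem A now applies.

Every surface of genus two is hyperelliptic, and a mirror meets it in one or three circles. Doubling a free boundary pair of pants gives the case of three circles. This proves Corollary C, except for the case of two orthogonal mirrors. In that case (1) shows that $H$ is a disc or an annulus with two corners. If it is an annulus, one of the mirrors meets $M$ in three circles. ∎

## 4. Every solution has the same index

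Let $M$ be as in Theorem A. On $G$-invariant functions consider
$$Q(f)=\int_M|\nabla f|^2-(|A|^2+2)f^2 .$$
Define the Jacobi fields
$$f_0=\langle\partial_\varphi,N\rangle,\qquad \psi=\langle\partial_\theta,N\rangle=x_3N_4-x_4N_3 .$$
The field $f_0$ is $G$-invariant and is nonzero at the corners.

Both halves $M\cap\{x_3\ge0\}$ and $M\cap\{x_4\ge0\}$ have genus zero, so Proposition 2 applies to both. At a corner, $A$ is nonzero, trace-free and diagonal in the basis $e_3,e_4$. We can therefore choose $N$ so that
$$N_4>0\ \text{ on }\{x_4>0\},\qquad N_3<0\ \text{ on }\{x_3>0\},\qquad \psi>0\ \text{ on }\operatorname{int}H.\tag{2}$$

**Proposition 4.** *On $G$-invariant functions, $Q$ has index $2k-1$ and kernel $\mathbb Rf_0$.*

This follows at once from the next two lemmas.

**Lemma 5.** *A space of smooth $G$-invariant functions on which $Q\le0$ has dimension at most $2k$.*

*Proof.* Given $f$, we seek a $G$-invariant tangent field $Y$ such that $V=fN+Y$ preserves the conformal structure to first order. By the Fredholm alternative, $Y$ exists exactly when $fA$ is orthogonal to the $G$-invariant trace-free, divergence-free symmetric tensors. It is then unique. These tensors form the tangent space to the Teichmüller space of a disc with $2k$ marked boundary points. So this imposes $2k-3$ linear conditions on $f$.

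Along the variation $(x+\epsilon V)/|x+\epsilon V|$, energy and area differ by $O(\epsilon^4)$. Hence
$$Q(f)=\sum_{j=1}^4\int_M|\nabla V_j|^2-2V_j^2 .$$
The components $V_3,V_4$ have mean zero by symmetry. Impose the two further conditions $\int V_1=\int V_2=0$. If $Q(f)\le0$, Proposition 2(c) now gives $V=Lx$ with $L$ linear.

Since $V\cdot x=0$, Lemma 3 shows that $L$ is skew. It also commutes with $G$, so $V\in\mathbb R\,\partial_\varphi$. Thus $2k-1$ linear conditions force $f\in\mathbb Rf_0$. ∎

**Lemma 6.** *There is a space of Lipschitz functions on $H$, of dimension at least $2k-1$, on which $\int_H|\nabla f|^2-|A|^2f^2\le0$.*

*Proof.* The $G$-invariant function $n=N_1+iN_2$ satisfies $\Delta n=-|A|^2n$, with Neumann conditions on $\partial H$.

*Step 1: zeros of $n$.* We have $\operatorname{Re}(n\bar z)=-x_3N_3-x_4N_4$. By (2), this is positive on open lower sides and negative on open upper sides. At the corners $n\bar z=\pm i$.

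These signs alternate. Indeed, each side is an embedded arc in a half-mirror with both ends on $C$, and $N$ is its normal there. So $N$ points in opposite directions along $C$ at the two ends. Thus $n\bar z$ has no zeros on $\partial H$ and has winding number $\pm k$.

Complementary minors of an orthogonal matrix agree up to sign. Applied to the matrix formed by $x$, $N$ and a tangent frame, this gives
$$|\operatorname{Jac}z|=\psi,\qquad |\operatorname{Jac}n|=\tfrac12|A|^2\psi\qquad\text{on }H.$$
By Proposition 2(b), $z$ has at most one zero in $H$, and such a zero is simple. So the winding number of $n$ is at least $k-1$ in absolute value.

In $\operatorname{int}H$, the map $n$ is a local diffeomorphism except at the finitely many umbilics. There it is a branched cover, because $N$ is a branched conformal immersion with tangent plane $T_pM$, and this plane projects isomorphically to the $z$-plane. So $n$ has finitely many zeros $p_1,\dots,p_\ell$, with multiplicities $d_j\ge1$ satisfying
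$$\textstyle\sum_j d_j\ge k-1 .$$

*Step 2: level curves of $\vartheta=\arg n$.* Suppose $d\vartheta=0$ at a non-umbilic point. Then $(in,0)\in\mathbb R^4$ is orthogonal to $N$ and to $T_pM$, so it is parallel to $x$, and the point is a corner. Hence $\vartheta$ has finitely many critical points. Let $E\subset\mathbb R/2\pi\mathbb Z$ be the set of critical values.

The smooth form $*\operatorname{Im}(\bar n\,dn)=|n|^2*d\vartheta$ is closed, and its pullback to $\partial H$ vanishes. So it equals $d\beta$ for a function $\beta$ with $\beta=0$ on $\partial H$.

Along a level curve of $\vartheta$ with value outside $E$, both $|n|$ and $\beta$ are strictly monotone. Such a curve cannot be closed, join two zeros, or join two boundary points. It therefore runs from some $p_j$ to $\partial H$, and along it
$$\int|n|^2|\nabla\vartheta|\,ds=|\beta(p_j)|.\tag{3}$$
The curves leaving $p_j$ are labelled by a lifted argument in $\mathbb R/2\pi d_j\mathbb Z$.

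The set $Z=\{n=0\}\cup\vartheta^{-1}(E)$ is a finite graph. Every component of $H\setminus Z$ reaches $\partial H$, so $Z$ contains no cycle.

*Step 3: test functions.* For each $j$, choose a real trigonometric polynomial $v_j$ on $\mathbb R/2\pi d_j\mathbb Z$ with frequencies in $\{0,1/d_j,\dots,1\}$. This gives $2\sum d_j+\ell$ parameters. Define $v$ on $H\setminus Z$ by giving each level curve leaving $p_j$ the value of $v_j$ at its label.

Let $T$ be a component of $Z\setminus\{n=0\}$, and let $e(T)$ be the number of its ends at zeros of $n$. Each such end has a label. Require the corresponding $e(T)$ values of the $v_j$ to agree. Since $Z$ is a forest, these are $\sum_T(e(T)-1)\le\ell-1$ conditions.

Under these conditions $v$ extends continuously to $H\setminus\{n=0\}$. Indeed, $|n|$ increases along the level curves, so a limit of level curves leaves a zero through one end and then stays in the same $T$.

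The functions $f=|n|v$ are Lipschitz, and they form a space of dimension at least $2\sum d_j+1\ge2k-1$. Away from the zeros,
$$\Delta|n|+|A|^2|n|=|n||\nabla\vartheta|^2 .$$
Integrate by parts, noting that the boundary terms at the zeros vanish. The coarea formula and (3) then give
$$\int_H|\nabla f|^2-|A|^2f^2=\int_H|n|^2\big(|\nabla v|^2-v^2|\nabla\vartheta|^2\big)=\sum_j|\beta(p_j)|\int_0^{2\pi d_j}(v_j'^2-v_j^2)\le0.\qquad∎$$

## 5. The degree

Consider the metrics
$$\gamma_\alpha=dt^2+\alpha(t)^2d\varphi^2+\cos^2t\,d\theta^2 .$$
The round metric corresponds to $\alpha=\sin t$. Fix a smooth odd function $\zeta$ with $\zeta'(0)=1$, $\zeta''<0$ on $(0,1)$, and $\zeta$ constant on $[1,\infty)$. For an integer $m\ge7$ and $0<\delta<1$, let $\gamma_{m,\delta}$ be the metric with
$$\alpha(t)=\tfrac1m\sin t+(1-\tfrac1m)\,\delta\,\zeta(t/\delta).$$
It is smooth on $\mathbb S^3$, and $\alpha\le\min(t,\ t/m+\delta)$.

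The curvature operator is diagonal. The coordinate planes have curvatures
$$K=-\alpha''/\alpha\ge 2/(\pi m),\qquad 1,\qquad \alpha'\tan t/\alpha\ge0 .$$
Hence $\mathrm{Ric}\ge2/(\pi m)$. The same bound holds along the linear interpolation from $\sin t$ to $\alpha$.

For any of these metrics $\gamma$, define $f_0$ and $\psi$ as before, using $\gamma$. Let $\mathcal S(\gamma)$ be the set of closed embedded $G$-invariant $\gamma$-minimal surfaces such that:

- the quarter $H$ is a disc with $2k$ corners;
- $\psi>0$ on $\operatorname{int}H$, for a suitable choice of $N$;
- $e_1\in M$ and $f_0(e_1)>0$.

By (2) and the alternation of signs at the corners, every surface in Theorem A can be rotated in $\varphi$ so that it lies in $\mathcal S(\gamma_{\rm round})$. Call $M\in\mathcal S(\gamma)$ *nondegenerate* if its $G$-invariant Jacobi fields are the multiples of $f_0$.

The field $\psi$ is odd under both reflections, so $\psi=x_3x_4\tilde\psi$ with $\tilde\psi$ smooth. In fact
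$$\tilde\psi>0\quad\text{on all of }M.\tag{4}$$
On open sides this is the Hopf lemma. At a corner, $\psi$ has exactly four nodal sectors, so its leading harmonic polynomial has degree two.

Let $\mathbb D=\{t<\pi/2\}$ be the open disc with coordinates $(t,\varphi)$ and metric $dt^2+\alpha^2d\varphi^2$.

**Lemma 7.** *If $M\in\mathcal S(\gamma)$, then $H\setminus C$ is the graph of a function $\theta$ over a region of $\mathbb D$. Each complementary region is cut off by a single side. In particular, $\theta$ extends continuously to $\mathbb D$ by the constants $0$ and $\pi/2$.*

*Proof.* By (4), the projection to $\mathbb D$ is a local diffeomorphism on $\operatorname{int}H$ and has a fold along each open side. Each side projects to a simple arc dividing $\mathbb D$ in two. Attach to $H\setminus C$, along each side, the part of $\mathbb D$ lying on the other side of the fold. This gives a proper local homeomorphism from a connected surface to $\mathbb D$, hence a homeomorphism. ∎

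The graph function satisfies
$$\operatorname{div}\frac{\cos^2t\,\nabla\theta}{\sqrt{1+\cos^2t\,|\nabla\theta|^2}}=0.\tag{5}$$
The vector field in (5) has length at most $\cos t$. Its flux across a curve equals the flux of the Killing field $\partial_\theta$ across the corresponding curve in $M$.

**Proposition 8.** *Suppose that, for some $m$ and $\delta$, the set $\mathcal S(\gamma_{m,\delta})$ is empty or consists of one nondegenerate surface. Then $\mathcal S(\gamma_{\rm round})$ has at most one element.*

*Proof.* Let $\gamma^\tau$, $\tau\in[0,1]$, be the interpolating metrics, and put $\mathcal Z=\{(\tau,M):M\in\mathcal S(\gamma^\tau)\}$.

By (4), $\mathcal Z$ is open in the set of $G$-invariant minimal surfaces through $e_1$. It is also compact. Indeed, Choi–Schoen gives smooth limits with $\psi\ge0$ on $H$. A surface of genus at least two is not invariant under a circle action, so $\psi\not\equiv0$. The strong maximum principle then gives $\psi>0$ on $\operatorname{int}H$.

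Let $J$ be the Jacobi operator on $G$-invariant functions, with the sign convention that the mean curvature $\mathcal H$ has linearization $-J$. By compactness, there are $G$-invariant functions $h_1,\dots,h_p$ on $\mathbb S^3$ whose restrictions span the cokernel of $J$ at every point of $\mathcal Z$. For $a\in\mathbb R^p$, write $h_a=\sum a_ih_i$.

Let $\mathcal W$ be the set of $(\tau,M,b,a)$ near $\mathcal Z\times\{(0,0)\}$ such that $M$ is $G$-invariant, $e_1\in M$, $b\in\mathbb R$, and
$$\mathcal H_{\gamma^\tau}(M)=bf_0+h_a .$$
Since $f_0(e_1)\ne0$, the linearized equation is surjective. By the implicit function theorem and elliptic regularity, $\mathcal W$ is a smooth $(p+1)$-manifold, and $\tau$ is a submersion on it.

Since $\partial_\varphi$ is Killing, $\int\mathcal Hf_0=0$. So $a=0$ forces $b=0$, and the zero set of $a:\mathcal W\to\mathbb R^p$ is the compact set $\mathcal Z$.

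We now orient $\mathcal W$. Let $\operatorname{pr}$ be the $L^2$ projection onto $\mathbb Rf_0$, and put $L=-J+\operatorname{pr}$. At a point of $\mathcal Z$, the tangent space to the $\tau$-slice is
$$\{(v,b,a):-Jv=bf_0+h_a,\ v(e_1)=0\}\cong\{(u,a):Lu=h_a\},$$
where $u=v-\operatorname{pr}v-bf_0$. Its top exterior power is the determinant line of $L$.

Orient this line by deforming $L$ to the positive operator $L+\lambda$, with $\lambda$ large. This choice is continuous on $\mathcal Z$, so it orients a neighbourhood of $\mathcal Z$. At a nondegenerate surface $L$ is invertible, and the zero of $a$ on the slice has sign $(-1)^{\operatorname{ind}L}$.

The degrees of $a$ on the slices $\tau=0$ and $\tau=1$ agree. By Proposition 4, every zero for the round metric is nondegenerate and has sign $(-1)^{2k-1}$. At the other end, the degree has absolute value at most one. ∎

## 6. Shortening the circle $C$

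### 6.1 The limit $\delta\to0$

Away from $C'$, the metrics $\gamma_{m,\delta}$ converge to the metric $\gamma_{m,0}$ with $\alpha=\frac1m\sin t$. This is the quotient of the round metric by the rotation $z\mapsto e^{2\pi i/m}z$.

**Lemma 9.** *Fix $m\ge7$. Let $M_i\in\mathcal S(\gamma_{m,\delta_i})$ with $\delta_i\to0$. Then the sides of the quarters $H_i$ stay a positive distance from $C'$.*

*Proof.* Constants below are independent of $i$, which we omit. By (E), the areas are bounded. Let $d_-\le d_+$ be the minima of $t$ on the two types of sides. Suppose that $d_-\to0$ along a subsequence.

*Both types of sides approach $C'$.* For $d_-<s<d_+$, balance the flux of $\partial_\theta$ on $H\cap\{t<s\}$. The sides in this region are all of one type, and they contribute at least $2(s-d_-)\cos s$. The flux through $\{t=s\}$ is at most $2\pi\alpha(s)\cos s$. Thus $s-d_-\le\pi(s/m+\delta)$, which gives
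$$d_+\le2(d_-+\pi\delta)\to0 .$$
By Lemma 7, every level curve $\Gamma_c=H\cap\{\theta=c\}$ with $0<c<\pi/2$ meets $\{t\le d_+\}$. By the maximum principle for (5), a regular level has no closed component.

*Choice of a level.* Since $\psi>0$, the surface $\operatorname{int}H$ is stable. Apply the stability inequality to a fixed cutoff function of $(t,\theta)$. The area bound gives
$$\int_{H\cap\{t\le1,\ \pi/8\le\theta\le3\pi/8\}}|A|^2+\mathrm{Ric}(N,N)\le C_0 .$$
Let $N_\theta=\psi/\cos t$ be the component of $N$ along the unit vector $\partial_\theta/\cos t$. Since $H$ is a graph,
$$\int_{H\cap\{t<2s\}}N_\theta\le4\pi s^2 .$$
For fixed small $s$, the coarea formula gives a regular value $c\in[\pi/8,3\pi/8]$ with
$$\int_{\Gamma_c\cap\{t\le1\}}|A|^2+\mathrm{Ric}(N,N)\le C_1,\qquad\int_{\Gamma_c\cap\{t<2s\}}N_\theta\le C_1s^2 .$$
Here $C_1$ is independent of $s$.

Let $p$ minimize $t$ on $\Gamma_c$, and take the arc of length $2s$ centred at $p$. The disc $\{\theta=c\}$ is totally geodesic, so $|dN_\theta|\le|A|$ along this arc. Hence $N_\theta=O(\sqrt s)$ on it, and we fix $s$ so that $N_\theta\le1/2$.

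Regarded as an embedded arc in $\mathbb D$, it then has geodesic curvature $|k_g|\le2|A|$. Also $K\le2\,\mathrm{Ric}(N,N)$ along it. So $\int(k_g^2+K)$ is bounded.

*Blow-up.* Rescale $\mathbb D$ by $1/\max(t(p),\delta)$. Both $\int k_g^2$ and $\int K$ tend to zero. A subsequence of the arcs therefore converges in $C^1_{\rm loc}$ to a complete geodesic.

This geodesic lies in a flat cone of angle $2\pi/m$ and avoids the vertex, or it lies in a smoothing of that cone. In the second case $K=0$ along it, so it avoids the smoothed part. Since $2\pi/m<\pi$, such a geodesic crosses itself transversally. This contradicts embeddedness. ∎

**Lemma 10.** *A subsequence of the $M_i$ converges smoothly, with multiplicity one, on $\mathbb S^3\setminus C'$. The closure of the lift of the limit to the round sphere is a closed embedded minimal surface of area at most $8\pi$.*

*Proof.* By (E) and (W), a limit exists on $\mathbb S^3\setminus C'$. By Lemma 9, over a fixed disc $\{t<t_1\}$ the quarter $H_i$ is either empty or a graph over the whole disc, with $0<\theta<\pi/2$. The interior gradient estimate [DLR] gives smooth convergence on the punctured disc.

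Lift the limit to the round sphere, and let $\theta$ be its graph function. The puncture is removable by the classical argument, as follows. Let $\theta'$ solve (5) on a small full disc with the same boundary values [DHL]. Test the difference of the two equations with $\eta(\theta-\theta')$, where $\eta$ cuts off the puncture and $\int|\nabla\eta|\to0$. The vector field in (5) is bounded and strictly monotone in $\nabla\theta$, so $\theta=\theta'$.

The closure $\widetilde M$ of the lift is thus a closed minimal surface. By the maximum principle it is also embedded at the points of $C'$. The cutoff argument of Section 2, applied at the punctures as well, gives multiplicity one. So the convergence is smooth.

If the discs $H_i$ missed $\{t<t_1\}$, then $\widetilde M$ would have $m$ components, contradicting (E). Hence the quarter of $\widetilde M$ is an $m$-fold cover of a disc branched at one point, and so is a disc. Proposition 2(d) now applies. ∎

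### 6.2 The limit $m\to\infty$

Multiply lengths by $m$ and put $X=(X_3,X_4)=m(x_3,x_4)$. Near $C$, the metrics converge to the flat metric $d\varphi^2+dX^2$ on $(\mathbb R/2\pi\mathbb Z)\times\mathbb R^2$.

Up to translation in $\varphi$, the $G$-invariant Scherk surfaces meeting the axis $X=0$ in $2k$ points are
$$S_\omega:\quad\cos^2\omega\,\cosh\frac{kX_3}{\cos\omega}-\sin^2\omega\,\cosh\frac{kX_4}{\sin\omega}=\sin k\varphi,\qquad0<\omega<\frac\pi2 .$$
The end in the positive quadrant is asymptotic to the plane
$$X_3\sin\omega-X_4\cos\omega=k^{-1}\sin2\omega\,\log\tan\omega .$$
So the flux of $\partial_\theta$ through this end is
$$\Phi(\omega)=\frac{2\pi}{k}\sin2\omega\,\log\tan\omega.\tag{6}$$
The only zero of $\Phi$ is $\omega=\pi/4$, and it is simple.

**Lemma 11.** *For each $m$, let $M^m$ be any limit obtained in Lemma 10. After rescaling, $M^m\to S_{\pi/4}$ smoothly on compact sets, with multiplicity one.*

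*Proof.* The surfaces have genus $k-1$. Apply the monotonicity formula to the cones in $\mathbb R^4$ over their lifts, which have area at most $8\pi$. Together with (W), this gives a subsequential limit through the origin. Its lift to $\mathbb R^3$ has area at most $2\pi R^2$ in balls of radius $R$, counted with multiplicity.

There are thus at most two components, and each is periodic. By (MW), the limit is either a Scherk surface of multiplicity one or a union of planes parallel to the axis.

Suppose it is a union of planes. Then $G$-invariance and the area bound force it to be a single mirror, say $\{X_4=0\}$. Its multiplicity is two, because $M^m$ is orthogonal to $C$ at $e_1$. Away from a discrete set $Y$, the surface $M^m$ consists of two graphs exchanged by $\rho_4$. Consequently each lower side shrinks to a point of $Y\cap C$.

Let $\mu_m$ be the value of $X_4$ on the upper graph over a fixed point of $C\setminus Y$. We have $\Delta X_4=-2m^{-2}X_4$. Harnack's inequality therefore gives $X_4\asymp\mu_m$ and $|\nabla X_4|=O(\mu_m)$ on compact subsets of that graph. In particular,
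$$\int_{\rm upper\ sides}X_4\ge c\,\mu_m\qquad\text{for some }c>0 .$$

Near a point of $Y\cap C$, choose on the round lift a $G$-invariant linear function $\ell$ with $\ell\to1$. Apply Green's formula to $X_4$ and $\ell$ on the part of $H$ in a small fixed ball about that point. It shows that the lower sides have total length $O(\mu_m)$. Since they shrink to the axis,
$$\int_{\rm lower\ sides}X_3=o(\mu_m).$$
But the two integrals are equal, by the balance of the flux of $\partial_\theta$ on $H$. This is a contradiction.

So the limit is a translate of some $S_\omega$. Its sides are compact, and the same flux balance gives $\Phi(\omega)=0$. Thus $\omega=\pi/4$. The normalization at $e_1$ fixes the translation. ∎

By Lemma 10, we can choose $\delta_m$ so small that the following holds. On $\{t\ge1/2\}$, after rescaling, $\gamma_{m,\delta_m}$ is within $1/m$ of $\gamma_{m,0}$ in $C^m$, and every element of $\mathcal S(\gamma_{m,\delta_m})$ is within $1/m$ in $C^m$ of one of the limits in Lemma 10. By Lemma 11, every sequence $M_m\in\mathcal S(\gamma_{m,\delta_m})$ then converges after rescaling to $S=S_{\pi/4}$.

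**Proposition 12.** *For large $m$, the set $\mathcal S(\gamma_{m,\delta_m})$ is empty or consists of one nondegenerate surface.*

*Proof.* Choose $R$ so that the sides of $S$ lie in $\{|X|<R\}$. For large $m$ the same holds for $M_m$. By Lemma 7, the quarter of $M_m$ is then a graph over the entire closed disc $\{|X|\ge R\}\subset\mathbb D$. In particular, its flux through $\{|X|=R\}$ is zero.

Suppose that for infinitely many $m$ there are distinct elements $M_m$ and $M_m'$. On larger and larger compact sets, write $M_m'$ as the normal graph of a function $v_m$ over $M_m$. Then $v_m$ is $G$-invariant and $v_m(e_1)=0$. By unique continuation,
$$\epsilon_m=\sup_{|X|\le2R}|v_m|>0 .$$
The maximum principle for (5) gives
$$\sup_{|X|\ge R}|\theta_m-\theta'_m|=\max_{|X|=R}|\theta_m-\theta'_m|=O(\epsilon_m).$$
Hence a subsequence of $v_m/\epsilon_m$ converges to a nonzero $G$-invariant Jacobi field $v$ on $S$ with
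$$v(0)=0,\qquad v=O(1+|X|),\qquad\dot\Phi(v)=0.\tag{7}$$
Here $\dot\Phi(v)$ is the first variation of the flux of $\partial_\theta$ through the loop $\{|X|=R\}$ in the quarter.

Suppose instead that $M_m$ is degenerate for infinitely many $m$. Take a nonzero $G$-invariant Jacobi field $v_m$ with $v_m(e_1)=0$. The quotient $v_m/\psi$ solves the linearization of (5). The same argument again produces a nonzero $v$ satisfying (7).

It remains to exclude such a $v$. The ends of $S$ are conformally punctured discs, and the Gauss map extends smoothly across the punctures. Linear growth in $|X|$ is logarithmic growth at a puncture. So $v=c|X|+O(1)$, with the same $c$ on all four ends by symmetry.

Let $v_\omega$ be the Jacobi field obtained by varying $\omega$. It has the same form, with $c\ne0$. Thus $v-\lambda v_\omega$ is bounded for some $\lambda$.

The surface $S$ is a $k$-fold cover of a Scherk quotient whose Gauss map has degree one. Its Gauss map is therefore branched only at the ends, where the normals lie on one great circle. By (MR) and $G$-invariance,
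$$v=\lambda v_\omega+\lambda'f_0 .$$
Now $\dot\Phi(f_0)=0$, while $\dot\Phi(v_\omega)=\Phi'(\pi/4)\ne0$ by (6). So (7) gives $\lambda=0$. Since $f_0(0)\ne0$, it then gives $\lambda'=0$. This contradicts $v\neq0$. ∎

**Proof of Theorem A.** By Propositions 8 and 12, $\mathcal S(\gamma_{\rm round})$ has at most one element. It contains a rotated copy of $M$ and a rotated copy of $\xi_{g,1}$, so these coincide. ∎
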